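# Inventory Routing and Submodular Joint Replenishment Have No Constant-Factor Approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been a long-standing open question whether the inventory routing problem (IRP) and the submodular joint replenishment problem (SJRP) have constant-factor approximation algorithms. We show that neither does unless P = NP, even with linear holding costs. Unconditionally, the standard LP relaxation has unbounded integrality gap for both problems. For SJRP we also improve the best approximation ratio from $O(\log\log T)$ to $O((\log\log\log T)^2)$, where $T$ is the number of days.

## 1. Introduction

There are $N$ items and $T$ days. Ordering a set $S$ of items on any day costs $f(S)$, where $f$ is monotone and subadditive and $f(\emptyset)=0$. A demand specifies an item, a quantity and a due day $t$. It must be served by an order containing that item on some day $s\le t$, at a nonnegative holding cost that is nonincreasing in $s$. Holding costs are *linear* if they equal a fixed rate times the quantity times $t-s$. The goal is to minimize the total ordering and holding cost.

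- In **IRP**, the items are points of a metric space, and $f(S)$ is the length of a shortest tour through $S$ and a depot.
- In **SJRP**, $f$ is submodular. A special case is a *coverage function*: each item needs some weighted resources, and $f(S)$ is the total weight of the resources needed by at least one item of $S$.

In a *window instance* there are no holding costs, and each item $i$ must be ordered during a given interval $W_i$. The standard LP relaxation is then

$$\min\sum_{t,S}f(S)\,y_t^S\quad\text{subject to}\quad \sum_{t\in W_i}\sum_{S\ni i}y_t^S\ge1\ \text{ for all } i,\qquad y\ge0 .$$

### Previous results

Cheung, Elmachtoub, Levi and Shmoys [2] gave an $O(\log NT)$-approximation for SJRP, and constant factors for tree, laminar and cardinality costs. Fukunaga, Nikzad and Ravi [3] gave a constant factor for IRP restricted to periodic schedules. Nagarajan and Shi [4] obtained $O(\log T/\log\log T)$ for both problems with polynomial holding costs. They wrote:

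> "Obtaining a constant-factor approximation algorithm for submodular JRP and IRP on general metrics (even with linear holding costs) remain the main open questions."

The best known ratio for both problems is $O(\log\log\min(N,T))$, due to Bosman and Olver [5]. In July 2026, Levi, Perakis and Zhang [6] obtained constant factors for a further class of submodular costs, and recorded both general questions as open.

To my knowledge, only constant lower bounds were known. APX-hardness is inherited from metric TSP and from additive joint replenishment [7], and the latter has integrality gap at least 1.245 [8].

### New results

**Theorem 1.** For every constant $\rho$, it is NP-hard to approximate IRP within $\rho$, and NP-hard to approximate SJRP within $\rho$. Both statements hold with linear holding costs. The second holds for explicitly given coverage functions.

**Theorem 2.** The standard LP has unbounded integrality gap for both problems. For SJRP the gap is $\Omega(\log^*T)$.

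**Theorem 3.** SJRP has a polynomial-time $O((\log\log\log T)^2)$-approximation algorithm, relative to the standard LP.

Theorem 1 answers both questions of [4]. In Theorem 3, $T$ can be replaced by $\min(N,T)$, because [5, Section 3] reduces the problem to horizon $N^2$ at a constant-factor loss.

### Related techniques

Parts of our arguments resemble the method of Mari, Pawłowski, Ren and Sankowski [1] for stochastic online aggregation on a tree. They split an instance into a heavy part and a light part. The heavy part is served by a shared backbone, and light requests are charged individually. The backbone is computed by bottom-up saturation and is served "blindly", at times aligned to powers of two. There are three points of resemblance.

- **Section 3** uses a heavy/light split in a lower bound. We extract a backbone from an arbitrary IRP solution. If its heavy edges are too few to form a hitting set, many clients must be paid for individually. These charges add up over scales.
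- **Section 4** forces an SJRP solution to be blind, and shows that blind decisions cannot be aligned with constant loss.
- **Section 5** applies a form of saturation and power-of-two alignment to round a fractional SJRP solution.

We also use the random high-girth construction of Erdős and Hajnal [9]. High girth appears in routing hardness in the work of Andrews [10]. Lemma 9 is in the spirit of the tower-type constructions of Jakobsen, Sørensen and Conitzer [11]. Merging adjacent days of a fractional solution appears in [5].

Throughout, $[n]=\{1,\dots,n\}$ and logarithms are binary.

## 2. The common framework for hardness

A hypergraph $H=(V,E)$ is *$\Delta$-bounded* if all hyperedge sizes and all vertex degrees lie between $1$ and $\Delta$. Let $\tau$ be the minimum size of a hitting set, that is, a vertex set meeting every hyperedge. The following lemma is standard. We include the Lund–Yannakakis reduction [12] to confirm that both bounds are constant.

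**Lemma 4.** For every $C$ there is a $\Delta$ such that estimating $\tau$ within a factor $C$ is NP-hard on $\Delta$-bounded hypergraphs.

*Proof.* A Label Cover instance is a bipartite graph with a map $\pi_{uv}$ on each edge. Labels $a$ at $u$ and $b$ at $v$ satisfy the edge if $\pi_{uv}(a)=b$. For every $\eta>0$, it is NP-hard to distinguish satisfiable instances from those in which at most an $\eta$ fraction of the edges can be satisfied. This holds for biregular graphs whose degrees and alphabet sizes depend only on $\eta$ [13].

Replace each vertex by as many copies as its degree, and each edge by a complete bipartite graph. This preserves the value and makes the graph regular, say with $n$ vertices.

Let $H$ have the (vertex, label) pairs as vertices. For each edge $uv$ and each set $B$ of labels of $v$, create the hyperedge
$$\{(u,a):\pi_{uv}(a)\in B\}\cup\{(v,b):b\notin B\}.$$
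Sizes and degrees are bounded in terms of $\eta$. A satisfying labeling gives $\tau\le n$.

Conversely, a hitting set of size at most $Cn$ gives each vertex $w$ a label set $A_w$. Taking $B=A_v$ shows that $\pi_{uv}(A_u)$ meets $A_v$. At least half of the edges have at most $4C$ labels at each end. So choosing a random label from each $A_w$ satisfies an expected fraction at least $1/(32C^2)$. Take $\eta$ smaller than this. ∎

A family of intervals is *laminar* if any two are nested or disjoint.

**Lemma 5.** Take a window instance with laminar windows, constant $T$, and $\mathrm{OPT}\le U$ for a given polynomially bounded positive integer $U$. In polynomial time one can build an instance with the same $f$, linear holding costs, and optimum in $[\mathrm{OPT},\mathrm{OPT}+1]$.

*Proof.* Add $[T]$ to the laminar family. Let $r(t)$ be the size of its smallest member containing both $t$ and $t+1$. Put $R=NTU$, and define dates $\theta_1=1$ and $\theta_{t+1}=\theta_t+R^{r(t)}$. The new horizon $\theta_T$ is polynomial.

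An item with window $[a,b]$ of size $w$ gets one demand of $R^{T-w}$ units, due on $\theta_b$. The holding rate is $1/(NTR^T)$.

Every useful order can be postponed to the next date of the form $\theta_t$. By subadditivity this does not increase the cost, so we may assume that only these dates are used.

Serving the item on $\theta_t$ with $t\in[a,b]$ has holding cost at most $1/N$, because $\theta_b-\theta_a\le TR^w$. If $a>1$, laminarity gives $r(a-1)\ge w+1$. So serving it with $t<a$ costs at least $R/(NT)=U\ge\mathrm{OPT}$. Both bounds follow. ∎

Sections 3 and 4 prove the next statement for IRP and for coverage SJRP, respectively.

**Proposition 6.** For each fixed $\Delta$ there are constants $T$ and $\beta\ge1$, and a polynomial-time map from $\Delta$-bounded hypergraphs to laminar window instances with $T$ days, such that
$$\beta\tau/8\le\mathrm{OPT}\le3\beta\tau .$$

*Proof of Theorem 1.* Apply Proposition 6 and then Lemma 5. The resulting optimum lies in $[\beta\tau/8,\,4\beta\tau]$. A $\rho$-approximation would therefore estimate $\tau$ within $32\rho$ for every fixed $\Delta$. For a suitable $\Delta$ this is NP-hard by Lemma 4. ∎

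For both reductions, fix a $\Delta$-bounded $H$ and put $p=\Delta^2$. Then $|E|\le\Delta\tau$ and $|V|\le p\tau$. Greedily choose two colorings:

- $\chi:V\to[p]$, which is injective on every hyperedge;
- $\kappa:E\to[p]$, which gives different colors to distinct intersecting hyperedges.

## 3. Inventory routing

### 3.1 Sparse lists of tuples

**Lemma 7.** For every $p$ there is a $d$ with the following property. For all $P$ and $g$, there are an integer $M$ and $P$ lists of tuples from $[M]^p$, each tuple carrying a *slot* in $[d]$, such that:

1. Two tuples with the same list and slot differ in every coordinate.
2. The bipartite multigraph joining every tuple of every list to its $p$ entries in $[M]$ has no cycle of length at most $g$.
3. If $S_1,\dots,S_p\subseteq[M]$ each have size at least $M/2$, then every list has at least $M$ tuples in $S_1\times\dots\times S_p$.

It is essential that $d$ does not depend on $P$ or $g$.

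*Proof.* Put $r=8p2^p$ and $d=2pr^2$. Fill each list with $rM$ independent uniform tuples, and let $M\to\infty$.

For a fixed list and fixed sets $S_i$, the expected number of tuples in the product is at least $8pM$. By the Chernoff bound, this number is below $4pM$ with probability at most $e^{-pM}$. There are at most $P2^{pM}$ choices of a list and sets. So with probability $1-o(1)$, all these numbers are at least $4M$.

The expected number of cycles through exactly $u$ tuples is at most $(PrM)^up^{2u}M^{-u}$, which does not depend on $M$. So with probability $1-o(1)$, there are at most $M$ cycles of length at most $g$.

Two tuples of one list *conflict* if they agree in some coordinate. A tuple has at most $pr$ conflicts in expectation. Call it *crowded* if it has at least $d$. By Markov's inequality, a list has at most $pr^2M/d=M/2$ crowded tuples in expectation, and hence at most $M$ with probability at least $1/2$. The lists are independent, so this holds for all of them with probability at least $2^{-P}$.

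For large $M$, all three events occur together with positive probability. Delete the crowded tuples and one tuple from each short cycle. Each list loses at most $2M$ tuples, which gives (2) and (3). Each remaining tuple has fewer than $d$ conflicts, so assigning slots greedily gives (1). ∎

### 3.2 Construction

Put $b=pd+1$. We build graphs $G_0,\dots,G_b$, where $G_j$ has horizon $T_j$ and the following structure.

- Every edge has length $b^{-j}$. The edges are partitioned into *lanes* $(v,t)$, for $v\in V$ and $t\in[T_j]$. Each lane is a path of length 1.
- Some vertices are *clients*. Every other vertex lies on exactly one lane.
- Each client has a window and a hyperedge $e$. For each $v\in e$ it lies on one lane $(v,t)$, with $t$ in its window. It lies on no other lanes.

The graph $G_0$ has $T_0=1$, one isolated edge for each $v\in V$, and no clients.

Suppose $G_{j-1}$ is given. Index its edges by pairs $(v,\alpha)$, where $\alpha\in A=[T_{j-1}]\times[b^{j-1}]$ records the day of the lane and the position along it.

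Choose a coloring $\psi$ of $E$ that gives different colors to distinct hyperedges at distance at most $b^j$ in the intersection graph of $E$. A number of colors depending only on $\Delta$ and $j$ suffices. Apply Lemma 7 with $g=2b^j+2$, using one list for each pair of an $\alpha\in A$ and a color of $\psi$. Build $G_j$ as follows.

1. Take $M$ copies of $G_{j-1}$ and put $T_j=MT_{j-1}$. Copy $a$ gets the $a$-th block of $T_{j-1}$ consecutive days, with its lanes and windows shifted accordingly. Call the vertices and edges of these copies *old*.
2. Subdivide every old edge into $b$ equal pieces. Name its $pd$ interior points by the pairs in $[p]\times[d]$.
3. Consider each $\alpha\in A$, each $e\in E$, and each tuple $\gamma$ in list $(\alpha,\psi(e))$, with slot $\sigma$. For every $v\in e$, take the point $(\kappa(e),\sigma)$ on edge $(v,\alpha)$ of copy $\gamma_{\chi(v)}$. Identify these points into one *new client*, with hyperedge $e$ and window $[T_j]$.

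No point is used twice in step 3: the point determines $e$ through $v$ and $\kappa$, and then determines $\gamma$ by Lemma 7(1). By Lemma 7(2), the entries of a tuple are distinct, so no two points of one copy are identified. The stated structure is preserved, and the windows are laminar.

All parameters depend only on $\Delta$, so the lists can be found by exhaustive search in constant time.

Put $G=G_b$ and $T=T_b$. Give the vertices of $G$ the metric $\min(2,\mathrm{dist}_G)$, and add a depot at distance 1 from all of them. The items of the IRP instance are the clients, with their windows.

**Upper bound.** Let $C$ be a minimum hitting set. On each day $t$, traverse the lanes $(v,t)$ with $v\in C$. Each costs at most 3, including travel from and to the depot. Every client is visited within its window, so $\mathrm{OPT}\le3\tau T$.

### 3.3 Lower bound

A *trip* in $G_j$ is a nonempty connected subgraph of total length at most 1, together with a day. Its cost is 1 plus its length. A *plan* is a collection of trips such that every client lies on a trip whose day is in its window. Let $c_j$ be the minimum cost of a plan in $G_j$.

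**Lemma 8.** For $1\le j\le b$,
$$\frac{c_j}{T_j}\ \ge\ \min\left(\frac\tau4,\ \frac{c_{j-1}}{T_{j-1}}+\frac{\tau}{2b}\right).$$

*Proof.* Take an optimal plan in $G_j$, and assume $c_j<\tau T_j/4$. If the day of a trip $Z$ lies in block $a$, the *home part* of $Z$ is its intersection with the subdivided copy $a$.

**Step 1: a nonempty home part is connected.** Consecutive clients on a path share a lane, so their hyperedges intersect. A trip has at most $b^j$ edges. Hence the hyperedges of any two of its clients are at distance at most $b^j$ in the intersection graph.

It follows that distinct new clients of $Z$ come from distinct tuples, viewed as nodes of the multigraph in Lemma 7(2). Indeed, the same tuple would force the same $\alpha$ and the same $\psi$-color, hence the same hyperedge and the same client.

Suppose the home part is disconnected. Take a shortest path in $Z$ joining two of its components. This path uses no edge of copy $a$. Split it into maximal subpaths lying in single copies $a_1,\dots,a_u$, where $u\le b^j$.

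Only new clients belong to several copies. So the two ends and the splitting points are distinct new clients, and they have distinct tuples $\gamma^0,\dots,\gamma^u$. Then
$$a,\ \gamma^0,\ a_1,\ \gamma^1,\ \dots,\ a_u,\ \gamma^u,\ a$$
is a closed walk in the multigraph with no repeated edge. Its length is $2u+2\le g$, contradicting Lemma 7(2).

**Step 2: backbones and individual charges.** The *backbone* of $Z$ consists of the old vertices in its home part and the old edges lying entirely in its home part. A simple path between old vertices of a subdivided copy uses only whole old edges. So by Step 1, the backbone is either empty or a trip of that copy of $G_{j-1}$. Give an empty backbone cost 0.

The old clients of copy $a$ have their windows inside block $a$. Therefore the backbones from block $a$ form a plan for that copy. In total, the backbones cost at least $Mc_{j-1}$.

View backbones as subgraphs of $G_j$. If the backbone of $Z$ is nonempty, then by connectivity $Z$ has at least as many edges outside it as vertices outside it. If it is empty, then $Z$ has at most one more vertex than it has edges. In both cases,
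$$\mathrm{cost}(Z)-\mathrm{cost}(\text{backbone of }Z)\ \ge\ b^{-j}\cdot\#\{\text{vertices of $Z$ outside its backbone}\}.$$

Call a new client *missed* if it lies on no backbone. Every client lies on some trip, so
$$c_j\ \ge\ Mc_{j-1}+b^{-j}\cdot\#\{\text{missed clients}\}.\tag{1}$$

**Step 3: many clients are missed.** Call an edge $(v,\alpha)$ of $G_{j-1}$ *heavy* if it belongs to a backbone in more than $M/2$ copies, and *light* otherwise. The total length of the backbones is less than $\tau MT_{j-1}/4$, and an old edge has length $b^{-(j-1)}$. So fewer than $\tau|A|/2$ edges are heavy.

Let $h_\alpha$ be the number of $v$ for which $(v,\alpha)$ is heavy. At least $\tau-h_\alpha$ hyperedges avoid these vertices, since adding one vertex from each such hyperedge gives a hitting set. Summing over $\alpha$, there are at least $\tau|A|/2$ pairs $(\alpha,e)$ such that $(v,\alpha)$ is light for all $v\in e$.

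Fix such a pair. For $v\in e$, let $S_{\chi(v)}$ be the set of copies in which $(v,\alpha)$ belongs to no backbone. For every other color $i$, let $S_i=[M]$. By Lemma 7(3), list $(\alpha,\psi(e))$ has at least $M$ tuples in $S_1\times\dots\times S_p$. Each of them gives a missed client.

Thus at least $M\tau|A|/2$ clients are missed. Now (1) gives $c_j\ge Mc_{j-1}+\tau T_j/(2b)$. ∎

Applying Lemma 8 for $j=1,\dots,b$ gives $c_b\ge\tau T/4$.

It remains to turn tours into trips. Take a nonempty tour of length $\ell$, and delete its two depot legs and all its hops of length 2. Suppose $u$ pieces remain. They can be realized as walks in $G$ of total length $\ell-2u$.

All edges of $G$ have length $b^{-b}$, so a walk of length $\lambda$ splits into at most $\lambda+1$ walks of length at most 1. The resulting trips, all on the day of the tour, cost at most $2(\ell-2u)+u\le2\ell$.

Hence $\mathrm{OPT}\ge c_b/2\ge\tau T/8$. This proves Proposition 6 for IRP, with $\beta=T$.

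*Proof of Theorem 2 for IRP.* Let $H$ consist of all $k$-subsets of $[2k]$, so $\tau=k+1$. Ordering the clients of each lane $(v,t)$ on day $t$ with weight $1/k$ is feasible for the LP and costs at most $6T$. The gap is therefore at least $(k+1)/48$. ∎

## 4. Submodular joint replenishment

If each item had an arbitrary *set* of permitted days, it would be easy to encode hitting set. The difficulty is that windows are intervals, so unrelated items can agree on a round date inside their windows.

To prevent this, we represent labels by random days. An item that knows only the days of its own labels will be unable to name a useful day that decodes to any other label.

### 4.1 Hiding labels in time

When the days are the strings of a fixed length in lexicographic order, a *cylinder* is the set of all strings with a given prefix. Cylinders form a laminar family of intervals.

**Lemma 9.** Let $q\ge1$ and $M\ge2$ be integers. Define
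$$T_0=M+q,\qquad T_{k+1}=M^{T_k+1},\qquad \varepsilon_k=(3q)^k\,q/M .$$
For every $k\ge0$ there is a finite probability space, with rational probabilities, that carries days $X_1,\dots,X_q\in[T_k]$, an interval $J\subseteq[T_k]$ containing them, and a decoder $D:[T_k]\to[q]$, such that:

- **(a)** $\Pr[D(X_\lambda)\ne\lambda]\le\varepsilon_k$ for every $\lambda\in[q]$.
- **(b)** For every $L\subseteq[q]$ with $|L|\le k$, and every fixed integer-valued function $\varphi$ of $X_L=(X_\lambda)_{\lambda\in L}$,
$$\Pr\big[\varphi(X_L)\in J\ \text{ and }\ D(\varphi(X_L))\notin L\big]\le\varepsilon_k .$$

For $k\ge1$, the days are strings and $J$ is a cylinder.

*Proof.* For $k=0$, choose $U$ uniformly from $\{0,\dots,M-1\}$. Put $X_\lambda=U+\lambda$, $J=[U+1,U+q]$ and $D(U+\lambda)=\lambda$, with $D$ arbitrary elsewhere. Property (a) is clear. Property (b) holds because a fixed integer lies in $J$ with probability at most $q/M$.

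For the inductive step, let $(Y,I,D')$ be the days, interval and decoder for $k$, and put $h=T_k$. Extend $D'$ arbitrarily to $0$ and $h+1$. The new days are the strings in $[M]^{h+1}$. Write $\mathrm{lcp}$ for the length of the longest common prefix of two strings. Choose an independent uniform string $c$, and define:

- $X_\lambda$ consists of the first $Y_\lambda$ digits of $c$, followed by fresh uniform digits;
- $J=\{t:\mathrm{lcp}(t,c)\ge\min_{\lambda\in[q]} Y_\lambda\}$;
- $D(t)=D'(\mathrm{lcp}(t,c))$.

Except with probability $1/M$, we have $\mathrm{lcp}(X_\lambda,c)=Y_\lambda$. So (a) holds with error $\varepsilon_k+1/M\le\varepsilon_{k+1}$.

For (b) with $L=\emptyset$, a fixed string lies in $J$ only if its first digit matches that of $c$. This has probability $1/M$.

Now let $1\le|L|\le k+1$, and call the event in (b) *failure*. For $\mu\in L$, let $E_\mu$ be the event that $Y_\mu=\max_{\lambda\in L}Y_\lambda$. We bound the probability that $E_\mu$ and failure both occur.

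Take uniform strings $\xi_\lambda$ for $\lambda\in L$, independent of each other and of $(Y,I,D')$. Conditioned on any value of $(Y,I,D')$ in $E_\mu$, the following procedure generates $(X_L,c)$ with the correct distribution:

- $X_\mu=\xi_\mu$.
- For $\lambda\in L\setminus\{\mu\}$, the string $X_\lambda$ takes its first $Y_\lambda$ digits from $\xi_\mu$ and its other digits from $\xi_\lambda$.
- The string $c$ takes its first $Y_\mu$ digits from $\xi_\mu$, and its other digits are fresh and uniform.

Use these formulas on the whole probability space. Put $t=\varphi(X_L)$, which we may assume is always a day, and put $y=\mathrm{lcp}(t,\xi_\mu)$. The key point is that $y$ depends only on $\xi$ and $Y_{L\setminus\{\mu\}}$.

Suppose $E_\mu$ and failure both occur. There are three cases.

1. *$y<Y_\mu$.* Then $\mathrm{lcp}(t,c)=y$. Since $t\in J$, we have $\min_\lambda Y_\lambda\le y<Y_\mu$, so $y\in I$. Also $D'(y)\notin L\setminus\{\mu\}$. By (b) for $k$, applied for each fixed $\xi$, this has probability at most $\varepsilon_k$.
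2. *$y\ge Y_\mu$, and $t$ agrees with $c$ in digit $Y_\mu+1$.* That digit of $c$ is fresh, so this has probability at most $1/M$.
3. *$y\ge Y_\mu$, and they disagree in that digit.* Then $\mathrm{lcp}(t,c)=Y_\mu$, so failure implies $D'(Y_\mu)\ne\mu$. By (a) for $k$, this has probability at most $\varepsilon_k$.

Summing over $\mu\in L$, failure has probability at most $q(2\varepsilon_k+1/M)\le\varepsilon_{k+1}$. ∎

### 4.2 The reduction

Put $K=p^2$, and use $[p]\times[K]$ as the set of labels. Apply Lemma 9 with $q=pK$ and $k=\Delta$, choosing $M$ so that $\varepsilon_k\le1/(2\Delta)$. Let $T=T_k$, and let $\Omega$ be the probability space. Both depend only on $\Delta$.

For $v\in V$, $e\in E$ and $s\in[K]^p$, define
$$\lambda(v,s)=(\chi(v),s_{\chi(v)}),\qquad L(e,s)=\{\lambda(v,s):v\in e\}.$$
A *line in direction $i$* is a set of $K$ points of $[K]^p$ that agree outside coordinate $i$.

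**Items.** There is an item $(e,s,x)$ for every $e\in E$, $s\in[K]^p$ and $x\in[T]^{L(e,s)}$. Its window is the smallest cylinder containing all entries of $x$.

**Resources.** There is a resource $(v,\ell,\omega)$ for every $v\in V$, every line $\ell$ in direction $\chi(v)$, and every $\omega\in\Omega$. Its weight is $\Pr[\omega]$. It is needed by the items
$$\big(e,\ s,\ X_{L(e,s)}(\omega)\big)\qquad\text{with } e\ni v\text{ and } s\in\ell .$$

The instance has polynomial size and laminar windows. The cost of a schedule is the sum, over all resources, of the weight times the number of days on which the resource is used.

**Upper bound.** Let $C$ be a minimum hitting set, and choose $u(e)\in e\cap C$ for each $e$. Order item $(e,s,x)$ on day $x_{\lambda(u(e),s)}$.

Resource $(v,\ell,\omega)$ is then used only on the days $X_{\lambda(u(e),s)}(\omega)$ with $e\ni v$ and $s\in\ell$. If $u(e)\ne v$, then $\chi(u(e))\neq\chi(v)$, so the label is determined by $\ell$ and the color of $u(e)$. This accounts for fewer than $p$ labels. The case $u(e)=v$ accounts for at most $K$ labels, and occurs only if $v\in C$.

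There are $K^{p-1}$ lines in each direction, and $|V|\le p\tau$. Hence
$$\mathrm{OPT}\le K^{p-1}(K\tau+p|V|)\le2K^p\tau .$$

**Lower bound.** Fix a feasible schedule, and let $\varphi_{e,s}(x)$ be a day in the window of item $(e,s,x)$ on which it is ordered. Consider the random day $t(e,s)=\varphi_{e,s}(X_{L(e,s)})$.

The window of the corresponding item lies inside the cylinder $J$, so $t(e,s)\in J$ always. By Lemma 9(b), $D(t(e,s))\in L(e,s)$ except with probability at most $1/(2\Delta)$.

Define the random set
$$C_s=\{v:\ D(t(e,s))=\lambda(v,s)\text{ for some }e\ni v\}.$$
It meets every hyperedge $e$ with $D(t(e,s))\in L(e,s)$. Adding one vertex from each other hyperedge gives a hitting set, so
$$\mathbb E|C_s|\ge\tau-|E|/(2\Delta)\ge\tau/2 .$$

Along a line $\ell$ in direction $\chi(v)$, the labels $\lambda(v,s)$ are distinct. Days with distinct decodings are distinct. So resource $(v,\ell,\omega)$ is used on at least $|\{s\in\ell:v\in C_s(\omega)\}|$ days. Summing over all resources, the schedule costs at least
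$$\sum_{s\in[K]^p}\mathbb E|C_s|\ge K^p\tau/2 .$$

This proves Proposition 6 for coverage SJRP, with $\beta=K^p$. The proof of Theorem 1 is now complete.

*Proof of Theorem 2 for SJRP.* Apply Lemma 9 with $q=2k$ and $M=2k(24k)^k$, so that $\varepsilon_k=4^{-k}$. Then $T=T_k$ satisfies $\log^*T=O(k)$.

Create an item $(L,x)$ for every $k$-subset $L\subseteq[2k]$ and every $x\in[T]^L$. Its window is the smallest cylinder containing the entries of $x$. For each outcome $\omega$, create one resource of weight $\Pr[\omega]$, needed by the items $(L,X_L(\omega))$.

For each label $\lambda$ and day $t$, order the set $\{(L,x):\lambda\in L,\ x_\lambda=t\}$ on day $t$ with weight $1/k$. This is feasible for the LP. That set costs $\Pr[X_\lambda=t]$, so the total cost is 2.

Now take any integral schedule, and decode the days on which resource $\omega$ is used. By Lemma 9(b), the expected number of $k$-sets that avoid all the resulting labels is at most $\binom{2k}k4^{-k}\le1$. Hitting all $k$-sets takes $k+1$ labels, so the expected number of labels is at least $k$. The schedule therefore costs at least $k$, and the gap is at least $k/2=\Omega(\log^*T)$. ∎

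## 5. A better algorithm for SJRP

For a set function $F$ with $F(\emptyset)=0$ and a vector $x\ge0$, the Lovász extension is
$$\hat F(x)=\int_0^\infty F(\{i:x(i)>\theta\})\,d\theta .$$
It is linear in $F$ and positively homogeneous in $x$. It also satisfies
$$\hat F(x)=\hat F(\min(x,\tfrac12))+\hat F((x-\tfrac12)^+).\tag{2}$$
It is monotone if $F$ is monotone, and subadditive if $F$ is submodular [14].

### 5.1 Removing holding costs

This step follows [4]. Solve the standard LP with holding costs, which can be done in polynomial time [2, 4]. Treat each demand as a separate copy of its item, which keeps $f$ monotone and submodular.

The LP distributes one unit of mass over the days for each item. Keep the latest half of this mass and double it. Call the resulting vectors $x_t$, so that $\sum_tx_t(i)=1$. By the properties above,
$$\Phi=\sum_t\hat f(x_t)$$
is at most twice the LP's ordering cost.

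The *span* of an item is the smallest interval containing the support of its mass. Serving an item anywhere in its span has holding cost at most twice its holding cost in the LP. So it suffices to assign every item a day in its span, with total ordering cost $O((\log\log\log T)^2)\,\Phi$.

### 5.2 Saturation

Let $n$ be a power of two, and let $y_0,\dots,y_{n-1}\ge0$ be vectors with $\sum_dy_d(i)=1$ for every item $i$. A *block of rank $a$* is an integer interval $[j2^a,(j+1)2^a)$ inside $[0,n)$.

Fill the blocks from the bottom up, with capacity $1/2$:
$$z_J=\min\Big(\tfrac12,\ \sum_{d\in J}y_d\Big).$$
Define the *overflow* $o_J$ and the *midpoint* $m(J)$ as follows.

- If $J=\{d\}$, then $o_J=y_d-z_J$ and $m(J)=d$.
- If $J$ has left half $J'$ and right half $J''$, then $o_J=z_{J'}+z_{J''}-z_J$ and $m(J)=\min J''$.

**Lemma 10.**

1. Each item has total overflow $1/2$. The blocks where its overflow is positive form a chain, and their midpoints lie in its span. Its overflow at a nonsingleton block is at most its mass in either half.
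2. Let $F_0,\dots,F_{n-1}$ be monotone submodular functions that vanish on $\emptyset$, and suppose every $F_{d+1}-F_d$ is monotone. Then
$$\sum_J\hat F_{m(J)}(o_J)\le\sum_d\hat F_d(y_d).$$

*Proof.* The overflows of an item telescope to $1-1/2$. For a nonsingleton block,
$$o_J=(z_{J'}+z_{J''}-\tfrac12)^+\le\min(z_{J'},z_{J''}).$$
So positive overflow requires mass in both halves, which puts the midpoint in the span. Positive overflow at any block also requires mass above $1/2$ in that block, so two such blocks cannot be disjoint. This proves part 1.

For part 2, take a nonsingleton $J$, and write $l=\min J$ and $m=m(J)$. By (2) and subadditivity,
$$\hat F_l(z_J)+\hat F_l(o_J)\le\hat F_l(z_{J'})+\hat F_l(z_{J''}).$$
Since $o_J\le z_{J''}$ and $F_m-F_l$ is monotone,
$$(\hat F_m-\hat F_l)(o_J)\le(\hat F_m-\hat F_l)(z_{J''}).$$
Adding the two inequalities gives
$$\hat F_l(z_J)+\hat F_m(o_J)\le\hat F_l(z_{J'})+\hat F_m(z_{J''}).$$
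Sum this over all nonsingleton blocks, and apply (2) at the singletons. The $z$-terms cancel, except for a nonnegative term at the root on the left side. ∎

### 5.3 Rounding

We apply saturation three times. Each application replaces the number of positions by roughly its logarithm.

**First application: from days to depths.** Pad the horizon so that $T=2^h$, and number the days from 0. Saturate the vectors $x_t$, with every cost function equal to $f$. Extend each item's chain to a full chain $B_0(i)\supset\dots\supset B_h(i)$, indexed by *depth*. Define
$$y_d(i)=2\,o_{B_d(i)}(i),\qquad F_d(S)=\sum_{B\text{ of depth }d}f(\{i\in S:B_d(i)=B\}).$$

Lemma 10 gives $\sum_dy_d(i)=1$ and $\sum_d\hat F_d(y_d)\le2\Phi$. Each $F_d$ is monotone and submodular. As $d$ grows, the partition of the items is refined, so marginal costs can only increase. Thus $F_{d+1}-F_d$ is monotone.

For $d>h$, put $y_d=0$ and $F_d=F_h$. Pad the number of depths to a power of two $n_1=O(\log T)$.

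Suppose each item is assigned a depth in the span of $y(i)$, and let $S_d$ be the set assigned depth $d$. We claim that this gives a schedule of cost at most
$$3\sum_dF_d(S_d).\tag{3}$$

Take $i\in S_d$ and put $B=B_d(i)$. If $o_B(i)>0$, then $m(B)$ lies in the span of $x(i)$. Otherwise $B$ lies strictly between two blocks of the chain with positive overflow. Then $x(i)$ has mass both inside and outside $B$, so its span contains the first or last day of $B$.

In either case $i$ can be served on one of three days that depend only on $B$. This proves (3).

**Second application: from depths to ranks.** Saturate the vectors $y_d$, with cost functions $F_d$. From now on, $o_J$ denotes these new overflows. Put
$$C_a=\sum_{J\text{ of rank }a}\hat F_{m(J)}(o_J),\qquad \mu_a(i)=\sum_{J\text{ of rank }a}o_J(i).$$
Then $\sum_aC_a\le2\Phi$ and $\sum_a\mu_a(i)=1/2$.

Extend each item's chain to a full chain $J_0(i)\subset J_1(i)\subset\cdots$, indexed by rank. Pad the number of ranks with zeros to a power of two $n_2=O(\log\log T)$. Put
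$$\Lambda=1+\log n_2=O(\log\log\log T),\qquad \delta=\frac1{4\Lambda}.$$

**Third application: classifying the items.** Apply Lemma 10(1) to the vectors $2\mu_a$. A chain has at most $\Lambda$ blocks, so each item has overflow at least $2\delta$ at some block $A$ of ranks. Put the item in the *class* of one such $A$. Then one of the following holds:

- $A=\{a\}$ and $\mu_a(i)\ge\delta$;
- the item has $\mu$-mass at least $\delta$ in each half of $A$.

**Lemma 11.** The items of class $A$ can be assigned depths in their spans so that $\sum_dF_d(S_d)\le(2/\delta)\sum_{a\in A}C_a$.

*Proof.* If $A=\{a\}$, give item $i$ the depth $m(J_a(i))$. This costs at most $C_a/\delta$.

Otherwise, assume the class is nonempty. Let $A'$ and $A''$ be the lower and upper halves of $A$, and put $r=\max A'$. For each block $K=[l,l')$ of rank $r$, let $Q_K$ be the set of items in the class with $J_r(i)=K$. In the sums below, $l$ and $l'$ are always the endpoints of $K$.

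For an item of $Q_K$, all overflow at ranks in $A'$ occurs at blocks inside $K$. So
$$\delta\mathbf 1_{Q_K}\le\sum_{J\subseteq K,\ \mathrm{rank}(J)\in A'}o_J .$$
These blocks have $m(J)\ge l$, and hence $F_l\le F_{m(J)}$. Therefore
$$\delta\sum_KF_l(Q_K)\le\sum_{a\in A'}C_a.\tag{4}$$

Give $i\in Q_K$ the depth $l$ if $l$ lies in its span. Let $Q'_K$ be the set of remaining items of $Q_K$.

The span of an item $i\in Q'_K$ meets $K$ but avoids $l$, so it lies to the right of $l$. Midpoints of blocks with rank in $A''$ are multiples of $2^r$. Hence every such block with $o_J(i)>0$ has $m(J)\ge l'$. In particular, $l'$ lies in the span of $i$. Give $i$ the depth $l'$.

To pay for the larger depth, define
$$w_d=\sum_{\mathrm{rank}(J)\in A'',\ m(J)=d}o_J,\qquad W_d=\sum_{d'\ge d}w_{d'} .$$
We have just shown that $\delta\mathbf 1_{Q'_K}\le W_{l'}$. Also $W_l=w_l+W_{l'}$. Monotonicity of $F_{l'}-F_l$ and subadditivity of $\hat F_l$ give
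$$\delta\,(F_{l'}-F_l)(Q'_K)\ \le\ \hat F_{l'}(W_{l'})-\hat F_l(W_{l'})\ \le\ \hat F_{l'}(W_{l'})-\hat F_l(W_l)+\hat F_l(w_l).$$
Sum over the consecutive blocks $K$. The first two terms on the right telescope, and $W_{n_1}=0$. So
$$\delta\sum_K(F_{l'}-F_l)(Q'_K)\le\sum_d\hat F_d(w_d)\le\sum_{a\in A''}C_a.\tag{5}$$

The assignment costs at most
$$\sum_K\big[F_l(Q_K\setminus Q'_K)+F_{l'}(Q'_K)\big]\le\sum_K\big[2F_l(Q_K)+(F_{l'}-F_l)(Q'_K)\big].$$
Now apply (4) and (5). ∎

*Proof of Theorem 3.* Combine the assignments of all classes, using subadditivity of each $F_d$. Each rank lies in $\Lambda$ blocks $A$. By Lemma 11 and (3), the ordering cost is at most
$$3\cdot\frac2\delta\cdot\Lambda\sum_aC_a\ \le\ 48\Lambda^2\Phi\ =\ O((\log\log\log T)^2)\,\Phi .$$
Every step takes polynomial time. ∎

## 6. What remains open

The constant-factor question is settled for both problems, but the exact growth rates are not. The integrality gap of SJRP lies between $\Omega(\log^*T)$ and $O((\log\log\log T)^2)$. For IRP the gap is unbounded, and the bound of [5] remains the best upper bound.
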